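\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bp}{\mathbf{p}}
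\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator*{\E}{\mathbb{E}}


\begin{document}
\title[The minimalist conjecture and Quartic Twists]{The minimalist conjecture for quartic twists of the Congruent Number Curve over fields containing $i$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field containing $i$. We prove that $100\%$ of the elliptic curves $y^2=x^3-dx$ over $K$ have finite $2^\infty$-Selmer group, and hence rank zero. Over $\Q(i)$ it follows that $100\%$ of these curves have non-zero central $L$-value and satisfy the full Birch and Swinnerton-Dyer conjecture. Rank zero was previously known for a positive proportion of them. We obtain the same finiteness theorem for the twists of order $2^m$ of abelian varieties with complex multiplication by $\Z[\mu_{2^m}]$.
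\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $K$ be a number field. An elliptic curve over $K$ with $j$-invariant $1728$ is a quartic twist
\[
E_d:\ y^2=x^3-dx,\qquad d\in K^\times/K^{\times4},
\]
of the congruent number curve. Descent bounds its rank linearly in the number $\omega(d)$ of primes that divide $d$. Over $\Q$, Caro \cite{Caro} compared this bound with the modular degree and deduced Watkins's conjecture for the quadratic twists. For the quartic twists, his lower bound for the $2$-adic valuation of the congruence number reaches about half of the descent bound.

The rank should usually be far below the descent bound. For $d\in K^\times/K^{\times n}$, define the \textit{height} $H(d)=\prod_\fp N\fp^{a_\fp}$, where $0\leq a_\fp<n$ and $a_\fp\equiv\nu_\fp(d)\pmod n$. The number of classes of height at most $X$ has order of magnitude $X$. If $i\in K$, the rank of $E_d(K)$ is even and the functional equation forces no central zero. The analogue of Goldfeld's conjecture \cite{Goldfeld} then takes the following form.

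\begin{conjecture}[Minimalist conjecture]\label{conj}
If $i\in K$, the classes $d\in K^\times/K^{\times4}$ with $\rank E_d(K)=0$ have density one when ordered by height.
\end{conjecture}

For quadratic twists of elliptic curves over $\Q$, Smith \cite{Smith1,Smith2,Smith3} proved that the rank is at most one with density one. Less is known for twists of higher order. Over $\Q$, Kane \& Thorne \cite{KT} studied the distribution of the $2$-isogeny Selmer group of $E_d$, and Koymans \& Smith \cite{KS} found that of the $3$-Selmer group in cubic twist families. The closest result to Conjecture \ref{conj} is due to Castillo, de Faveri \& Dunn \cite{CFD}. They prove by analytic methods that $E_d$ has rank zero over $\Q(i)$ for a positive proportion of squarefree $d\in\Z[i]$.

We prove the conjecture for every $K$. For $c>0$, write
\[
\mathcal E_c(X)=X\exp\left(-c\,\frac{\log\log X}{\log\log\log X}\right).
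\]

\begin{theorem}\label{main}
Let $K$ be a number field containing $i$. There is $c>0$ such that $\Sel_{2^\infty}(E_d/K)$ is finite for all but $O(\mathcal E_c(X))$ classes $d\in K^\times/K^{\times4}$ with $H(d)\leq X$. In particular, Conjecture \ref{conj} holds.
\end{theorem}

Over $\Q(i)$, the theorems of Burungale \& Tian \cite{BT} and Burungale \& Flach \cite{BF} turn this into a statement about $L$-functions.

\begin{corollary}\label{bsd}
For all but $O(\mathcal E_c(X))$ fourth power free $d\in\Z[i]$ of norm at most $X$, we have $L(E_d/\Q(i),1)\neq0$, and the full Birch and Swinnerton-Dyer conjecture holds for $E_d/\Q(i)$.
\end{corollary}

Thus $100\%$ of the quartic twists of the Hecke character of the congruent number curve have non-zero central value. Since the squarefree $d$ have positive density, this also holds for the family of curves in \cite{CFD}.

Our proof applies equally in higher dimension. If $\mu_n\subset K$ and $\Z[\mu_n]$ acts on an abelian variety $A/K$, we denote by $A_d$ the twist of $A$ by the Kummer character $\chi_d(g)=g(d^{1/n})/d^{1/n}$.

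\begin{theorem}\label{general}
Let $n=2^m$ with $m\geq2$, and let $K$ be a number field containing $\mu_n$. Let $A/K$ be an abelian variety of dimension $n/4$ with an embedding $\Z[\mu_n]\to\operatorname{End}_K(A)$. There is $c>0$ such that $\Sel_{2^\infty}(A_d/K)$ is finite for all but $O(\mathcal E_c(X))$ classes $d\in K^\times/K^{\times n}$ with $H(d)\leq X$.
\end{theorem}

This covers the Jacobians of the curves $y^2=x^{2g+1}-dx$, where $g$ is any power of $2$ and $\mu_{4g}\subset K$.

\begin{corollary}\label{average}
In the setting of Theorem \ref{general}, the average rank of $A_d(K)$ is zero.
\end{corollary}

We describe the Selmer group by a square matrix of arithmetic Milnor invariants. This point of view is due to Morishita \cite{Morishita} in the case of class groups. We then show that an infinite Selmer group forces many successive digits of suitable matrix coefficients to vanish, and that each of these digits is equidistributed. The use of grids of primes, and of cubes of twists governed by a Frobenius element, comes from Smith \cite{Smith1}. We carry it out with the Cauchy--Schwarz inequality for box norms \cite{Gowers}. A related trilinear estimate is proved in \cite{KS}.

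The main difficulty is that the Weil pairing gives the problem a hermitian symmetry. To reach corank zero one must control a \textit{diagonal} coefficient, and at the prime $2$ the governing invariant cancels on the diagonal. A similar difficulty arises for the negative Pell equation, where Koymans \& Pagano \cite{KP} use a higher R\'edei reciprocity law. Our new ingredient is Proposition \ref{diagonal}. It takes the arithmetic analogue of Milnor's cyclic symmetry \cite{Milnor} one degree beyond its leading term, and shows that at odd levels the cancelled invariant reappears in the next digit.

\section{Preliminaries}

We fix $n$, $K$ and $A$ as in Theorem \ref{general}. Implied constants, and the positive constants $c$, may depend on them. We take $X$ large and put $L=\log\log X$.

Let $\zeta$ generate $\mu_n$, and put $\OO=\Z_2[\zeta]$, $V=\Q_2(\zeta)$ and $\varpi=\zeta-1$. Since $m\geq2$, we have
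\[
\OO/\varpi^2=\F_2\oplus\F_2\varpi .
\]
The Tate module $T_2A$ is free of rank one over $\OO$. Galois acts on it by a character $\rho$ with values in the pro-$2$ group $\OO^\times$, and on $T_2A_d$ by $\rho_d=\rho\chi_d$.

\subsection{Generators and relations}
Fix a finite set $\Sigma_0$ of primes that contains the primes above $2$ and the bad primes of $A$, and such that the ring of $\Sigma_0$-integers is principal. Let $U$ be its unit group, and choose a generator $\pi_\fp$ of each prime $\fp\notin\Sigma_0$. Let $S$ be the union of $\Sigma_0$ and the primes of norm at most $2X$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $K$ unramified outside $S$. The field $K$ is totally complex, so its archimedean places play no role.

For $\fp\in S$, let $G_\fp$ be the maximal pro-$2$ quotient of the absolute Galois group of $K_\fp$. It is a Demushkin group with $2$ generators if $\fp\nmid2$, and with $2+[K_\fp:\Q_2]$ generators otherwise \cite[\S VII.5]{NSW}. We fix a minimal presentation of each $G_\fp$. For $\fp\notin\Sigma_0$ we take generators $\tau_\fp,\sigma_\fp$ with relator $\sigma_\fp\tau_\fp\sigma_\fp^{-1}\tau_\fp^{-N\fp}$, where $\tau_\fp$ generates inertia and $\chi_d(\tau_\fp)=\zeta^{\nu_\fp(d)}$. Note that $N\fp\equiv1\pmod4$.

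By Kummer theory, the $\tau_\fp$ can be completed to a minimal set of generators of $G$ by elements indexed by a set $Q_0$ with
\[
|Q_0|=\dim U/U^2=|\Sigma_0|+[K:\Q]/2.
\]
After multiplying these elements by powers of the $\tau_\fp$, we may assume that every $\chi_{\pi_\fp}$ is trivial on them. Let $F$ be the free pro-$2$ group on the corresponding symbols $x_q$, $q\in Q_0\sqcup(S\setminus\Sigma_0)$, and let $\cR=\ker(F\to G)$.

We lift to $F$ the images in $G$ of the chosen generators of each $G_\fp$. For $\fp\notin\Sigma_0$ we lift $\tau_\fp$ to $x_\fp$, and we call $y_\fp$ the lift of $\sigma_\fp$. Evaluating the relator of $G_\fp$ on the lifts gives an element $R_\fp\in\cR$.

\begin{lemma}\label{relations}
The elements $R_\fp$, $\fp\in S$, generate $\cR$ as a closed normal subgroup. The lifts can be chosen so that $\prod_{\fp\in S}R_\fp\in\cR^2[\cR,\cR]$.
\end{lemma}

\begin{proof}
The first assertion is Koch's presentation \cite[Chapter 11]{Koch}, and we recall the argument. The group $H^2(G,\F_2)$ is dual to $\cR/\cR^2[\cR,F]$, and pairing with $R_\fp$ gives the local invariant at $\fp$. Since the $S$-class group is trivial, $H^2(G,\F_2)$ embeds in the Brauer group of the ring of $S$-integers. Hence a class is determined by its local invariants, and these add up to zero. This proves the first assertion, and shows that $\prod R_\fp\in\cR^2[\cR,F]$.

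Write $\overline\cR=\cR/\cR^2[\cR,\cR]$ additively, and let $I_G$ be the augmentation ideal of $\F_2[[G]]$. We have just seen that $\sum R_\fp\in I_G\overline\cR$. If the lift of one local generator is multiplied by $e\in\cR$, then $R_\fp$ changes by the corresponding Fox derivative of the relator applied to $e$. For $\fp\notin\Sigma_0$, changing $y_\fp$ therefore adds an arbitrary element of $(1-\tau_\fp^{N\fp})\overline\cR=(1-\tau_\fp)\overline\cR$.

For $\fp\in\Sigma_0$, the Fox derivatives modulo $I_{G_\fp}^2$ form the matrix of the cup product \cite[\S III.9]{NSW}, which is invertible. They thus generate $I_{G_\fp}$ as a right ideal, and we can add an arbitrary element of $I_{G_\fp}\overline\cR$. Finally, the $\tau_\fp$ with $\fp\notin\Sigma_0$ and the $G_\fp$ with $\fp\in\Sigma_0$ generate $G$, because the $\Sigma_0$-class group is trivial. So the possible changes fill $I_G\overline\cR$.
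\end{proof}

We fix such lifts from now on.

\subsection{Magnus expansions}
For a free pro-$2$ group on symbols $x_q$, the substitution $x_q=1+T_q$ identifies the completed group ring with a ring of non-commutative power series. We write
\[
g=\sum_u\mu(u;g)T_u,\qquad \mu(u;g)\in\Z_2,
\]
where $u$ runs over the words in the indices and $T_u$ is the corresponding product. We use the same product notation for other indexed quantities. We denote by $|u|$ the length of $u$ and by $u^*$ the reversed word.

Let $\kappa$ be a character, put $t_q=\kappa(x_q)-1$, and let $z$ be the cocycle for $\kappa$ with $z(x_q)=w_q$. Substituting $\left(\begin{smallmatrix}t_q&w_q\\0&0\end{smallmatrix}\right)$ for $T_q$ gives
\begin{equation}\label{fox}
\kappa(g)=\sum_u\mu(u;g)t_u,\qquad z(g)=\sum_{u,q}\mu(uq;g)\,t_uw_q .
\end{equation}

\begin{lemma}\label{words}
Let $k\geq1$. Suppose that the expansion of $g$ modulo $2$ is $1+h$, where $h=\sum h(u)T_u$ has no terms of degree at most $k$.
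\begin{itemize}
\item[(I)] If $|u|=k+1$, then $h(u)=h(u^*)$.
\item[(II)] If $|u|=k+2$, then $h(u)+h(u^*)=\sum h(u')$. The sum is over the pairs of equal adjacent letters in $u$, and $u'$ is obtained by contracting the pair to one letter.
\item[(III)] The sum of $h$ over the $k+1$ insertions of a given letter in a given word of length $k$ is zero.
\end{itemize}
\end{lemma}

\begin{proof}
Inversion induces the anti-automorphism $T_q\mapsto T_q+T_q^2+\cdots$ modulo $2$. It sends $1+h$ to $(1+h)^{-1}$, which equals $1+h$ in degrees below $2k+2$. Degrees $k+1$ and $k+2$ give (I) and (II). The coproduct $T_q\mapsto T_q\otimes1+1\otimes T_q+T_q\otimes T_q$ sends $g$ to $g\otimes g$. The terms of bidegree $(1,k)$ give (III).
\end{proof}

\subsection{Character sums}
The first estimate is standard, compare \cite[Lemma 4]{HB}.

\begin{lemma}\label{bilinear}
Let $2\leq Y\leq Z$, and let $\alpha_\fp,\beta_\fq$ be complex numbers of modulus at most $1$, indexed by primes outside $\Sigma_0$. The quadratic residue symbol satisfies
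\[
\sum_{N\fq\leq Y}\ \sum_{N\fp\leq Z}\alpha_\fp\beta_\fq\left(\frac{\pi_\fq}{\fp}\right)\ll ZY^{1-c}.
\]
\end{lemma}

\begin{proof}
A non-principal ray class character modulo $\mathfrak f$ has sum $O(N\mathfrak f^{\,C}x^{1-1/[K:\Q]})$ over the ideals of norm at most $x$, for some constant $C$ \cite{Landau}. Fix an integer $e\geq(2C+1)[K:\Q]$. By H\"older's inequality, the $e$-th power of our sum is
\[
\ll Y^{e-1}\left|\sum_{N\fa\leq Z^e}\alpha'_\fa\sum_{N\fq\leq Y}\beta'_\fq\left(\frac{\pi_\fq}{\fa}\right)\right|,
\]
where $\fa$ is prime to $\Sigma_0$, $|\alpha'_\fa|\leq e!$ and $|\beta'_\fq|\leq1$. Cauchy--Schwarz in $\fa$ bounds this by a constant times
\[
Y^{e-1}Z^{e/2}\left(YZ^e+Y^{2+2C}Z^{e-e/[K:\Q]}\right)^{1/2}\ll Y^{e-1/2}Z^e.\qedhere
\]
\end{proof}

Next, let $K_2/K_1$ be a quadratic extension of number fields with character $\chi$. Let $e$ and $D$ be the degree and the absolute discriminant of $K_2$. By Lagarias \& Odlyzko \cite[Theorem 9.2]{LO}, if $\log x\geq10e(\log D)^2$, then
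\begin{equation}\label{chebotarev}
\sum_{N\mathfrak P\leq x}\chi(\mathfrak P)\log N\mathfrak P=-\frac{x^\beta}{\beta}+O\left(x\exp\left(-c\sqrt{(\log x)/e}\right)\right),
\end{equation}
with absolute constants. The first term occurs only if $L(s,\chi)$ has an exceptional real zero $\beta$. We also recall that the zeta function of a field of absolute discriminant $D>1$ has at most one zero in $[1-1/(4\log D),1)$, counted with multiplicity \cite[Lemma 3]{Stark}.

\subsection{Boxes}
Fix representatives for $U/U^n$. Every class in $K^\times/K^{\times n}$ is uniquely the product of one of them and powers $\pi_\fp^{a_\fp}$ with $0\leq a_\fp<n$. We cut $(\exp(L^3),\infty)$ into consecutive intervals $(x,x+x/\log X]$. Such an interval is in the \textit{first}, \textit{second} or \textit{third range} if $(\log\log x)/L$ belongs to
\[
(0.01,\,0.02],\qquad(0.1,\,0.2],\qquad(0.7,\,0.8],
\]
respectively. We write $[r]=\{1,\dots,r\}$.

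\begin{definition}
A \textit{box} is a set of classes
\[
d=b\,\pi_{\fp_1}\cdots\pi_{\fp_r},\qquad \bp=(\fp_1,\dots,\fp_r)\in P=P_1\times\cdots\times P_r,
\]
which contains a class of height at most $X$ and has the following properties. The element $b$ is fixed. It has at most $L/(\log L)^{3/2}$ prime factors outside $\Sigma_0$, all of norm at most $\exp(L^3)$. The set $P_j$ consists of the primes with norm in one of our intervals, and these intervals are distinct and in increasing order. Finally, $r\leq2L$, and each range contains at least $L/200$ of the $r$ intervals.
\end{definition}

We say that $j\in[r]$ lies in a range if its interval does. If this interval starts at $x$, the prime ideal theorem gives
\begin{equation}\label{size}
|P_j|\gg x/(\log X)^2.
\end{equation}

\begin{lemma}\label{boxes}
The boxes are disjoint, their union has $O(X)$ elements, and it contains all but $O(\mathcal E_1(X))$ classes of height at most $X$.
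\end{lemma}

\begin{proof}
Disjointness is clear. Since $(1+1/\log X)^{2L}\leq2$, the part prime to $\Sigma_0$ of any element of a box has norm at most $2X$. This gives the second assertion.

For the last one we count ideals $\fa$ of norm at most $X$. Those divisible by two primes, equal or not, from the same interval number $O(XL/\log X)$. Those with at least $s$ prime factors of norm at most $\exp(L^3)$ number $O(X(4\log L)^s/s!)$, which is small enough for $s=\lceil L/(\log L)^{3/2}\rceil$. For a set $\mathcal P$ of primes of norm at most $X$, let $\omega_{\mathcal P}(\fa)$ count the prime factors of $\fa$ in $\mathcal P$. The usual upper bound for multiplicative functions \cite[Theorem 01]{HT} gives
\[
\sum_{N\fa\leq X}z^{\omega_{\mathcal P}(\fa)}\ll X\exp\Big((z-1)\sum_{\fp\in\mathcal P}N\fp^{-1}\Big),\qquad z\in\{1/2,2\}.
\]
Hence the conditions on $r$ and on the ranges fail for $O(Xe^{-cL})$ ideals.
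\end{proof}

We now fix a box. All the estimates below are uniform in it.

\subsection{The Selmer matrix}
Let $\Sigma$ be the union of $\Sigma_0$ and the primes dividing $b$. Let $\cG$ be the disjoint union of the chosen sets of generators of the $G_\fp$ with $\fp\in\Sigma$, and put $Q=Q_0\sqcup(\Sigma\setminus\Sigma_0)\sqcup[r]$. Then
\begin{equation}\label{count}
|Q|-r=\tfrac12|\cG|=|\Sigma|+\tfrac12[K:\Q]=o(L/\log L).
\end{equation}
Let $F_0$ be the free pro-$2$ group on the $x_q$ with $q\in Q$. For $\bp\in P$, let $\varphi_\bp:F\to F_0$ send $x_{\fp_j}$ to $x_j$, fix $x_q$ for $q\in Q\setminus[r]$, and kill the other generators. By our choice of generators, $\rho_d=\kappa\circ\varphi_\bp$ for a character $\kappa$ of $F_0$ that does not depend on $\bp$. Put $t_q=\kappa(x_q)-1$, and let $\theta_q\in\F_2$ be the reduction of $t_q/\varpi$. For $j\in[r]$ we have $t_j=\varpi$ and $\theta_j=1$.

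For $a\in[r]$ put $y_a=\varphi_\bp(y_{\fp_a})$. For $a\in\cG$, let $y_a$ be the image under $\varphi_\bp$ of the lift of $a$. The numbers
\[
\mu_a(u)=\mu(u;y_a),\qquad a\in[r]\sqcup\cG,
\]
are our Milnor invariants. They are functions of $\bp$. Killing a generator does not change the coefficient of a word that avoids it, so
\begin{equation}\label{locality}
\text{$\mu_a(u)$ depends only on those $\fp_j$ for which $j=a$ or $j$ occurs in $u$.}
\end{equation}
Define a matrix $\cA=\cA(\bp)$ over $\OO$, with rows indexed by $[r]\sqcup\cG$ and columns by $Q$, by
\begin{equation}\label{matrix}
\cA_{aq}=\sum_u\mu_a(uq)\,t_u-\mathbf 1_{a=q\in[r]}\,\frac{\kappa(y_a)-1}{\varpi}.
\end{equation}

For $\fp\in\Sigma$, consider the cocycles $G_\fp\to V(\rho_d)$ whose class lies in the Kummer image $H^1_f$. Their values on the generators form a subspace, and we let $W\subset V^{\cG}$ be the direct sum of these subspaces. At each $\fp$ the coboundaries have dimension one. The space $H^1_f$ has dimension $[K_\fp:\Q_2]/2$ over $V$ if $\fp\mid2$, and it vanishes otherwise. Therefore $\dim W=|\cG|/2$. By \eqref{count}, $\cA$ induces a map
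\[
\cA':\ \OO^Q\longrightarrow\OO^{[r]}\oplus\OO^\cG/(W\cap\OO^\cG)
\]
between free modules of the same rank. The space $W$ depends only on the restrictions of $\chi_d$ to the $G_\fp$ with $\fp\in\Sigma$, hence only on the $\mu_a(j)$ modulo $n$ with $a\in\cG$ and $j\in[r]$.

\begin{lemma}\label{kernel}
If $\Sel_{2^\infty}(A_d/K)$ is infinite, then $\ker\cA'$ has rank at least $2$.
\end{lemma}

\begin{proof}
In this case $H^1_f(K,V(\rho_d))\neq0$. Counting coboundaries, the cocycles $z$ with class in this group form a space of dimension at least $2$. Each of them is a local coboundary at the primes not above $2$. It therefore vanishes on inertia wherever $\rho_d$ is unramified. Since $(z,\rho_d)$ has pro-$2$ image, $z$ factors through $G$, and its pullback to $F$ factors through $\varphi_\bp$. So it is determined by the vector $w=(z(x_q))_{q\in Q}$.

By \eqref{fox}, the $\cG$-coordinates of $\cA w$ are the values of $z$ on the local generators, and they lie in $W$. For $a\in[r]$, the restriction of $z$ to $G_{\fp_a}$ is the coboundary of $w_a/\varpi$. This says that $(\cA w)_a=0$.
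\end{proof}

We denote by $D_k(\bp)$ the number of elementary divisors of $\cA'$ that are divisible by $\varpi^k$, including those equal to zero.

We end this section with the form of Lemma \ref{relations} that we shall use. For $\nu\in\Sigma\sqcup[r]$, let $Z_\nu$ be the expansion modulo $2$ of $\varphi_\bp(R_\fp)-1$, where $\fp$ is the prime indexed by $\nu$. It has no terms of degree less than $2$. All the other $R_\fp$ are killed by $\varphi_\bp$. By Lemma \ref{relations}, $\sum_{\fp\in S}(R_\fp-1)$ lies in the square of the closed ideal of $\F_2[[F]]$ generated by the $R_\fp-1$. We fix one expression for it in terms of these generators and apply $\varphi_\bp$. This gives
\begin{equation}\label{identity}
\sum_\nu Z_\nu=\sum \gamma(u,\nu,u',\nu',u'')\,T_uZ_\nu T_{u'}Z_{\nu'}T_{u''},
\end{equation}
where each coefficient $\gamma\in\F_2$ depends only on the $\fp_j$ whose index occurs among its arguments.

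\section{Equidistribution of some Milnor invariants}

\subsection{Quadratic symbols}
Put $\ell_{aq}=\mu_a(q)\bmod2$. For distinct $i,j\in[r]$ we have $(-1)^{\ell_{ji}}=(\pi_{\fp_i}/\fp_j)$. Let $B=(B_{aa'})_{a,a'\in\cG}$ be the block diagonal matrix of the quadratic terms, modulo $2$, of the relators at the primes of $\Sigma$. It is the matrix of the local cup products, so it is symmetric and invertible. The quadratic part of \eqref{identity} is the law of quadratic reciprocity
\begin{equation}\label{quadratic}
\mathbf 1_{q'\in[r]}\,\ell_{q'q}+\mathbf 1_{q\in[r]}\,\ell_{qq'}=\sum_{a,a'\in\cG}B_{aa'}\ell_{aq}\ell_{a'q'}\qquad(q,q'\in Q).
\end{equation}

A bar will denote reduction modulo $\varpi$. Let $\mathcal S\subset\F_2^Q$ be the kernel of the rows of $\bar\cA$ indexed by $[r]$, that is, the space of solutions of
\begin{equation}\label{redei}
\sum_{q\in Q}\ell_{jq}(\psi_q+\theta_q\psi_j)=0\qquad(j\in[r]).
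\end{equation}
It contains $\theta$, and $2^{D_1}\leq|\mathcal S|$. For $\psi\in\F_2^Q$, define $\psi^\dagger\in\F_2^{[r]\sqcup\cG}$ by
\[
\psi^\dagger_j=\psi_j\quad(j\in[r]),\qquad
\psi^\dagger_a=\sum_{a'\in\cG}\sum_{q\in Q}B_{aa'}\ell_{a'q}\psi_q\quad(a\in\cG).
\]

\begin{lemma}\label{dual}
Every vector in the left kernel of $\bar\cA$ has the form $\psi^\dagger$ with $\psi\in\mathcal S$.
\end{lemma}

\begin{proof}
Let $\psi\in\F_2^Q$. By \eqref{quadratic}, the $q$-th coordinate of $\psi^\dagger\bar\cA$ vanishes if $q\notin[r]$, and it is the left side of \eqref{redei} if $q=j\in[r]$.

The vectors $(\ell_{aq})_{a\in\cG}$ with $q\notin[r]$ are independent. Indeed, a relation among them would give a quadratic extension of $K$ that is unramified everywhere and split at $\Sigma_0$. By \eqref{count} and \eqref{quadratic}, their span is its own orthogonal complement for $B$.

Now suppose that $v\bar\cA=0$, and choose $\psi$ agreeing with $v$ on $[r]$. Then $v+\psi^\dagger$ is supported on $\cG$ and annihilates this span. So it equals $\psi'^\dagger$ for some $\psi'$ vanishing on $[r]$. Thus $v=(\psi+\psi')^\dagger$, and $\psi+\psi'\in\mathcal S$ by the first paragraph.
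\end{proof}

\begin{definition}
A vector $\psi\in\F_2^Q$ is \textit{balanced} if, in each of the three ranges, the proportion of indices $j$ with $\psi_j=1$ lies in $[0.49,0.51]$. The point $\bp$ is \textit{generic} if every element of $\mathcal S\setminus\{0,\theta\}$ is balanced.
\end{definition}

\begin{proposition}\label{generic}
The proportion of $\bp\in P$ that are not generic is $O(e^{-cL})$. The average of $|\mathcal S|$ over $P$ is at most $\exp(o(L/\log L))$.
\end{proposition}

\begin{proof}
Suppose first that $\psi\neq0,\theta$ is constant on $[r]$. After adding $\theta$ if necessary, it vanishes on $[r]$. It then defines a quadratic extension of $K$ unramified outside $\Sigma$, and \eqref{redei} says that all the $\fp_j$ split in it. The logarithm of its discriminant is $O(L^4)$. The term $-x^\beta/\beta$ in \eqref{chebotarev} is decreasing in $x$. Hence, for $j$ in the third range, at most $2/3$ of the primes in $P_j$ split. So $\psi\in\mathcal S$ with probability at most $(2/3)^{L/200}$. By \eqref{count}, there are at most $\exp(o(L/\log L))$ such vectors.

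To treat the other vectors, call $(\ell_{aj})_{a\in\cG}$ the \textit{type} of $\fp_j$. Prescribe all the types, and take a non-zero linear form $\lambda$ in the symbols $\ell_{ji}$ with $i<j$. Choose a pair $(i,j)$ occurring in $\lambda$ and fix the other primes. Lemma \ref{bilinear} and \eqref{size} show that the sum of $(-1)^\lambda$ over the points with the prescribed types is $O(e^{-cL^3}|P|)$. There are only $e^{O(L^2)}$ choices of types and symbols. Up to an error $O(e^{-L^2})$ in total variation, the symbols are therefore uniform, independent, and independent of the types. As $|\mathcal S|\leq2^{3L}$, this error affects neither assertion.

Fix the types and a vector $\psi$ that is not constant on $[r]$. Write $s_{ij}=s_{ji}=\ell_{ji}$ for $i<j$. By \eqref{quadratic}, the system \eqref{redei} prescribes the $r$ sums $\sum_{i\neq j}s_{ij}(\psi_i+\psi_j)$. Its non-zero columns form the incidence matrix of a complete bipartite graph on $[r]$, which has rank $r-1$. So $\psi\in\mathcal S$ with probability at most $2^{1-r}$. There are $2^{|Q|}$ vectors in all, and $O(2^{|Q|}e^{-cL})$ of them are not balanced, by Hoeffding's inequality. Both assertions now follow from \eqref{count}.
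\end{proof}

\subsection{Cells}
From now on, $1\leq k\leq k_0+3$, where $k_0=\lfloor L/(1000\log L)\rfloor$.

\begin{definition}
A \textit{cell of level $k$} is a maximal subset of $P$ on which the norms $N\fp_j$, and all the $\mu_a(u)$ with $|u|\leq k$, are constant modulo $2^{k+m}$.
\end{definition}

The cells of level $k+1$ refine those of level $k$. Both $Q$ and $[r]\sqcup\cG$ have at most $3L$ elements, so the number of cells of level $k$ is at most
\begin{equation}\label{cells}
\exp\big((k+m)(3L)^{k+2}\big)\leq\exp(e^{L/500}).
\end{equation}
On each of them $W$ is constant and, by \eqref{fox} and \eqref{matrix}, so is $\cA$ modulo $\varpi^k$. Hence $D_1,\dots,D_k$ are constant as well.

Let $I\subset[r]$ have $k+2$ elements. An \textit{$I$-slice} is a set $\Omega\subset\prod_{j\in I}P_j$ obtained from a cell of level $k$ by fixing the coordinates outside $I$. A function $\Omega\to\F_2$ is \textit{negligible} if it is a sum of functions that each depend on at most $k+1$ coordinates. We write $f\sim f'$ if $f-f'$ is negligible.

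We call $I=I'\sqcup\{j_0,a_0\}$ \textit{admissible} if $I'$ consists of $k$ indices in the first range, and $j_0$ and $a_0$ lie in two of the ranges, that of $j_0$ being the earlier one.

\subsection{Invariants of higher order}

\begin{proposition}\label{box norm}
Let $I=I'\sqcup\{j_0,a_0\}$ be admissible and let $\Omega$ be an $I$-slice. Suppose that $f\sim\sum_u\mu_{a_0}(uj_0)\bmod 2$, where $u$ runs over the orderings of $I'$. Then
\[
\Big|\sum_{\Omega}(-1)^f\Big|\leq\exp(-e^{L/200})\prod_{j\in I}|P_j|.
\]
\end{proposition}

\begin{proof}
Put $J=I'\cup\{j_0\}$. We write the points of $\Omega$ as $(\bx,\fp)$, with $\bx\in\prod_{j\in J}P_j$ and $\fp\in P_{a_0}$. Let $\Omega'$ be the set of those $\bx$ that occur.

Let $\Lambda=\F_2[s_i:i\in I']/(s_i^2)$. This is the group ring of the group $\Upsilon\cong(\Z/2\Z)^k$ generated by the $1+s_i$. Let $\tp(\lambda)$ be the coefficient of $\prod s_i$ in $\lambda\in\Lambda$. On $\Gamma=\Lambda\rtimes\Upsilon$, define $\phi(\lambda,\upsilon)=(-1)^{\tp(\lambda)}$.

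For a family $\mathbf Y=(Y_j)_{j\in J}$ of non-empty sets $Y_j\subset P_j$, define a surjection $\Theta_{\mathbf Y}=(z,\upsilon):F\to\Gamma$ by
\[
x_\fq\mapsto(1,1)\quad(\fq\in Y_{j_0}),\qquad x_\fq\mapsto(0,1+s_i)\quad(\fq\in Y_i,\ i\in I'),
\]
sending the other generators to the identity. Let $J'\subset I'$. By \eqref{fox}, the coefficient of $\prod_{i\in J'}s_i$ in $z(g)$ is
\begin{equation}\label{multilinear}
\sum_{(\fq_j)\in\prod_{j\in J'\cup\{j_0\}}Y_j}\ \ \sum_{u\text{ an ordering of }(\fq_i)_{i\in J'}}\mu(u\,\fq_{j_0};g).
\end{equation}
When the $Y_j$ are the singletons given by $\bx$, we write $\Theta_\bx$. For this map, the hypothesis says that $f\sim\tp z(y_\fp)$.

\smallskip
\textit{Step 1: reduction to cubes.} For $g\in F$ we have
\[
z(gy_\fp g^{-1})=z(y_\fp)+(1+\upsilon(g))z(y_\fp)+(1+\upsilon(y_\fp))z(g).
\]
On $\Omega$, the element $\upsilon(y_\fp)$ is constant, and so is every coefficient of $z(y_\fp)$ except the top one. Thus the top coefficient of the second summand does not depend on the coordinate $j_0$. That of the third is a sum of terms, each of which does not depend on some coordinate in $I'$. Moreover, by \eqref{locality}, $\mathbf 1_\Omega$ is a product of functions of at most $k+1$ coordinates. It follows that
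\[
\mathbf 1_\Omega\,(-1)^f=\alpha(\bx)\,\phi\big(\Theta_\bx(gy_\fp g^{-1})\big)\prod_{j\in J}\alpha_{j,g}(\bx,\fp).
\]
Here $\alpha$ and $\alpha_{j,g}$ take values in $\{0,\pm1\}$. The function $\alpha$ is supported on $\Omega'$ and does not depend on $g$, and $\alpha_{j,g}$ does not depend on the coordinate $j$.

Let $\Xi$ be the average of $\mathbf 1_\Omega(-1)^f$ over $\prod_{j\in I}P_j$. We apply Cauchy--Schwarz once in each coordinate of $J$, which removes the $\alpha_{j,g}$. We then average over $g$ with respect to Haar measure. This gives
\begin{equation}\label{cauchy}
|\Xi|^{2^{k+1}}\leq\E_{\bx^0,\bx^1}\ \prod_{e\in\{0,1\}^J}\alpha(\bx^e)\ \E_{\fp}\,\E_{g}\prod_{e\in\{0,1\}^J}\phi\big(\Theta_{\bx^e}(gy_\fp g^{-1})\big),
\end{equation}
where $\bx^e$ takes its $j$-th coordinate from $\bx^{e_j}$.

By \eqref{size}, the pairs $\bx^0,\bx^1$ with a common coordinate contribute at most $\exp(-e^{L/100}/2)$. Consider any other pair for which all the $\bx^e$ lie in $\Omega'$, and let $Y_j$ consist of their two $j$-th coordinates. By \eqref{multilinear}, the last product in \eqref{cauchy} is $\phi(\Theta_{\mathbf Y}(gy_\fp g^{-1}))$. If $\upsilon\neq1$, the linear form $\lambda\mapsto\tp((1+\upsilon)\lambda)$ is non-zero, so $\phi$ has average zero on the conjugacy classes outside $\Lambda$. Consequently
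\begin{equation}\label{induced}
\E_g\phi\big(\Theta_{\mathbf Y}(gy_\fp g^{-1})\big)=2^{-k}\big(\Ind_\Lambda^\Gamma\phi\big)\big(\Theta_{\mathbf Y}(y_\fp)\big).
\end{equation}

\smallskip
\textit{Step 2: $\Theta_{\mathbf Y}$ factors through $G$.} We check that it kills every $R_\fq$. An invariant $\mu_a(u)$ with $|u|\leq k$ that involves only coordinates in $J$ takes the same value modulo $2$ at all the $\bx^e$. Its sum over a subcube of positive dimension is therefore even.

If $\fq\in Y_{j_0}$, this gives $\upsilon(y_\fq)=1$. If $\fq\in Y_i$ with $i\in I'$, it shows that \eqref{multilinear} vanishes for $g=y_\fq$ and $i\notin J'$, that is, $s_iz(y_\fq)=0$. In both cases $\Theta_{\mathbf Y}(y_\fq)$ commutes with the involution $\Theta_{\mathbf Y}(x_\fq)$, so $R_\fq$ is killed. If $\fq\in\Sigma_0$, the same argument shows that the lifted generators of $G_\fq$ map into the group of order two generated by $(\prod s_i,1)$. The relator lies in the Frattini subgroup, so it is killed too. For the remaining $\fq$, the element $x_\fq$ is killed, and hence so is $R_\fq$.

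\smallskip
\textit{Step 3: the sum over $\fp$.} Let $K_1/K$ be the extension of degree $2^k$ fixed by $\Lambda$, and let $\chi$ be the quadratic character of $K_1$ given by $\phi|_\Lambda$. Let $x$ be the left endpoint of the interval of $P_{a_0}$. Up to $O(\sqrt x)$, the sum of \eqref{induced} over $P_{a_0}$ equals $2^{-k}\sum\chi(\mathfrak P)$, taken over the primes of $K_1$ with norm in this interval.

The conjugate $\chi'$ of $\chi$ by some $1+s_i$ is different from $\chi$ and has the same $L$-function. Let $K_3/K_1$ be the biquadratic extension cut out by $\chi$ and $\chi'$. The field $K_3$ has degree $e^{o(L)}$, and it is unramified over $K$ outside $\Sigma_0$ and the $Y_j$. Let $D$ be its absolute discriminant. By \cite[\S1.3]{Serre} and the admissibility of $I$,
\[
\log D\leq e^{o(L)}\max_{\fq\in\bigcup Y_j}\log N\fq\leq(\log x)^{2/7+o(1)}.
\]
So \eqref{chebotarev} applies to $\chi$. Since $\zeta_{K_3}(s)=\zeta_{K_1}(s)L(s,\chi)^2L(s,\chi\chi')$, a real zero $\beta<1$ of $L(s,\chi)$ is a multiple zero of $\zeta_{K_3}$. Hence $\beta\leq1-1/(4\log D)$. By partial summation, $\sum\chi(\mathfrak P)\ll x\exp(-(\log x)^{1/3})$.

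We have $\log x\geq e^{L/10}$. By \eqref{size}, the average of \eqref{induced} over $\fp$ is therefore at most $\exp(-e^{L/40})$ in absolute value. Now \eqref{cauchy} gives $|\Xi|^{2^{k+1}}\leq2\exp(-e^{L/100}/2)$. The result follows, because $2^{k+1}=e^{o(L)}$.
\end{proof}

\section{Two digits of a matrix coefficient}

In this section $k\geq3$. We fix a cell of level $k$, a point $\bp^0$ in it, a row vector $v\in\OO^{[r]\sqcup\cG}$ and a column vector $w\in\OO^Q$. For $\bp$ in the cell, define $\epsilon_0(\bp),\epsilon_1(\bp)\in\F_2$ by
\begin{equation}\label{digits}
v\big(\cA(\bp)-\cA(\bp^0)\big)w\equiv\varpi^k(\epsilon_0+\epsilon_1\varpi)\pmod{\varpi^{k+2}}.
\end{equation}
We compute these digits on an $I$-slice, up to negligible functions. A superscript $0$ indicates the value at $\bp^0$.

\subsection{The expansion of the digits}
Let $1+h_a$ be the expansion modulo $2$ of $(y_a^0)^{-1}y_a$. Then $h_a$ has no terms of degree at most $k$. We denote its parts of degrees $k+1$ and $k+2$ by $h'_a$ and $h''_a$. Put $\ell_a=\sum_q\ell_{aq}T_q$, which is constant on the cell. Modulo $2$ and terms of degree above $k+2$, we have
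\begin{equation}\label{variation}
y_a-y_a^0=h'_a+h''_a+\ell_ah'_a.
\end{equation}
We say that a pair $(a,u)$ is \textit{full} if every element of $I$ either equals $a$ or occurs in $u$. By \eqref{locality} and \eqref{variation}, the function $h_a(u)$ is negligible when $|u|\leq k+2$ and $(a,u)$ is not full. If $|u|=k+1$, the pair is full exactly when $a\in I$ and $u$ is an ordering of $I\setminus\{a\}$.

For distinct $a,j\in I$, put
\[
M_{aj}=\sum_{u\text{ an ordering of }I\setminus\{a,j\}}h_a(uj).
\]
Up to a constant, $M_{a_0j_0}$ is the invariant of Proposition \ref{box norm}. Define a linear form $\cD$ on polynomials without constant term by $\cD(T_uT_q)=\theta_u\bar w_q$. Finally, define $v'_a,w'_q\in\F_2$ by
\[
v_a\kappa(y^0_a)\equiv\bar v_a+v'_a\varpi,\qquad w_q\equiv\bar w_q+w'_q\varpi\pmod{\varpi^2}.
\]

\begin{lemma}\label{expansion}
On every $I$-slice,
\[
\epsilon_0\sim\sum_{\substack{a,j\in I\\a\neq j}}\bar v_a\bar w_jM_{aj},\qquad
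\epsilon_1\sim\sum_{\substack{a,j\in I\\a\neq j}}(v'_a\bar w_j+\bar v_aw'_j)M_{aj}+\sum_{a\in[r]\sqcup\cG}\bar v_a\cD(h''_a).
\]
\end{lemma}

\begin{proof}
For $a\in[r]$ we have $\kappa(y_a)=\rho_b(\sigma_{\fp_a})\zeta^{\sum_{j\in[r]}\mu_a(j)}$. On the cell, this depends only on $\fp_a$, and it is constant modulo $\varpi^{k+1}$ by \eqref{fox}. So the last term of \eqref{matrix} contributes negligible functions to both digits.

In the first term of \eqref{matrix}, only the words $uq$ of length $k+1$ or $k+2$ contribute to \eqref{digits}. Only their coefficients modulo $2$ matter, since $\varpi^2\mid2$. By \eqref{variation} and the congruence $\kappa(y_a^0)\equiv1+\sum_q\ell_{aq}t_q\pmod{\varpi^2}$, their contribution is
\[
\sum_av_a\kappa(y_a^0)\sum_{|u|\in\{k,k+1\}}\ \sum_q h_a(uq)\,t_uw_q\pmod{\varpi^{k+2}}.
\]
The terms with $|u|=k+1$ give $\varpi^{k+1}\sum\bar v_a\cD(h''_a)$. Among those with $|u|=k$ we need only keep the full ones, and for these $t_u=\varpi^k$.
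\end{proof}

\subsection{Reciprocity}
For polynomials in the $T_q$, we apply the relation $\sim$ to each coefficient. Brackets denote commutators in the ring.

\begin{lemma}\label{reciprocity}
On every $I$-slice the following hold.
\begin{itemize}
\item[(I)] If $jua$ is an ordering of $I$, then $h_a(ju)\sim h_j(ua)$. Moreover, $M_{aj}\sim M_{ja}$ and $\sum_{j\in I\setminus\{a\}}M_{aj}=0$.
\item[(II)] We have
\[
\sum_{a\in[r]}[h''_a,T_a]+\sum_{a,a'\in\cG}B_{aa'}[h''_a,\ell_{a'}]\ \sim\ \sum_{a\in I}[h'_a,T_a]T_a+\sum_{a\in I}\big[\ell_a,[h'_a,T_a]\big].
\]
\end{itemize}
\end{lemma}

\begin{proof}
We compare \eqref{identity} at $\bp$ and at $\bp^0$, working modulo $2$ and terms of degree above $k+3$. Let $a\in[r]$ and put $\eta=(y_a^0)^{-1}y_a$. To this precision $x_a^{-N\fp_a}$ is constant on the cell, so
\[
1+Z_a=y_a^0\,(\eta x_a\eta^{-1}x_a^{-1})\,(y_a^0)^{-1}(1+Z_a^0).
\]
Since $\eta x_a\eta^{-1}x_a^{-1}=1+[h_a,T_a]\eta^{-1}x_a^{-1}$, we obtain
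\begin{equation}\label{tame}
Z_a-Z_a^0=[h'_a,T_a]+[h''_a,T_a]+[h'_a,T_a]T_a+\big[\ell_a,[h'_a,T_a]\big].
\end{equation}
For $\nu\in\Sigma$, the element $Z_\nu$ is a fixed power series in the $y_a-1$, $a\in\cG$. It has no linear term, and its quadratic term is given by $B$. For $a\in\cG$ all the coefficients of $h'_a$ are negligible. By \eqref{variation} and the symmetry of $B$,
\begin{equation}\label{wild}
\sum_{\nu\in\Sigma}(Z_\nu-Z_\nu^0)\sim\sum_{a,a'\in\cG}B_{aa'}[h''_a,\ell_{a'}].
\end{equation}

These computations also show that every $Z_\nu$ is constant on the cell in degrees at most $k+1$. On the right side of \eqref{identity}, the terms of degree at most $k+3$ involve only those degrees of $Z_\nu$ and $Z_{\nu'}$, and they have $|u|+|u'|+|u''|\leq k-1$. Their coefficients $\gamma$ thus depend on at most $k+1$ coordinates. Hence the right side is negligible, and $\sum_\nu(Z_\nu-Z_\nu^0)\sim0$.

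In degree $k+3$, this and \eqref{tame}, \eqref{wild} give (II), because $h'_a\sim0$ for $a\notin I$. In degree $k+2$ we get $\sum_{a\in[r]}[h'_a,T_a]\sim0$. The coefficient of $jua$ is $h_a(ju)+h_j(ua)$. Together with Lemma \ref{words}(I), this gives $M_{aj}\sim M_{ja}$. The last assertion of (I) follows from Lemma \ref{words}(III).
\end{proof}

\subsection{The diagonal}
If $\bar v=\bar w^\dagger$, the symmetry of $M_{aj}$ makes $\epsilon_0$ negligible. In this case we use the second digit. For $a\in[r]$, put
\[
\xi_a=v'_a+w'_a+\cD(\ell_a)\in\F_2.
\]
This depends on neither $\bp$ nor $I$.

\begin{proposition}\label{diagonal}
Suppose that $k$ is odd and $\bar v=\bar w^\dagger$. Let $I=I'\sqcup\{j_0,a_0\}$. Assume that $\bar w$ equals $0$ on $I'$ and $1$ on $\{j_0,a_0\}$, and that $\xi$ is constant on each of these two sets. Then $\epsilon_1\sim M_{a_0j_0}$ on every $I$-slice.
\end{proposition}

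\begin{proof}
Fix distinct $i_1,i_2\in I'$. Choose a function $o$ from words to $\F_2$ with the following two properties. First, $o(u)+o(u^*)=1$ whenever $u\neq u^*$. Second, $o(u)=1$ if both $i_1$ and $i_2$ occur in $u$ and every $i_1$ precedes every $i_2$. Define a linear form on homogeneous polynomials of degree $k+3$ by
\[
\cL(T_qT_uT_{q'})=\bar w_q\,\theta_u\,o(u)\,\bar w_{q'}.
\]
We apply $\cL$ to Lemma \ref{reciprocity}(II). For $a\in\{j_0,a_0\}$, we denote the other element of this pair by $\hat a$.

\smallskip
\textit{The left side.} Let $a\notin I'$, and let $\ell$ be a linear form in the $T_q$ with constant coefficients. Then
\[
\cL([h''_a,\ell])=\cD(\ell)\sum_{|u|=k+1}\sum_q\theta_u\bar w_q\big(o(u)h_a(uq)+o(u^*)h_a(qu^*)\big).
\]
We may restrict to the terms with $\bar w_q=1$ and $(a,uq)$ full. Then $u$ contains the $k\geq3$ distinct letters of $I'$, so $u\neq u^*$. The expression in parentheses is therefore
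\[
h_a(uq)+o(u^*)\big(h_a(uq)+h_a(qu^*)\big).
\]
By Lemma \ref{words}(II), the second summand vanishes unless $uq$ has two equal adjacent letters. If it does, the contracted word has length $k+1$, ends in $q$, and still forms a full pair with $a$. This forces $a\in\{j_0,a_0\}$, and the contracted word is $u'\hat a$ for an ordering $u'$ of $I'$.

Conversely, each such $u'\hat a$ comes from exactly $k+1$ words $uq$, one for each letter that can be doubled. All of them have $\theta_u=1$ and $o(u^*)=o(u'^*)$. Since $k+1$ is even, their contributions cancel. Thus
\[
\cL([h''_a,\ell])\sim\cD(\ell)\,\cD(h''_a).
\]
For $a\in I'$ and $\ell=T_a$ this also holds, both sides being zero. By the definition of $\bar w^\dagger$, we have $\cD(T_a)=\bar v_a$ for $a\in[r]$, and $\sum_{a'}B_{aa'}\cD(\ell_{a'})=\bar v_a$ for $a\in\cG$. Hence $\cL$ sends the left side to $\sum_a\bar v_a\cD(h''_a)$, up to a negligible function.

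\smallskip
\textit{The first sum on the right side.} Only $a\in\{j_0,a_0\}$ contributes. We have $\cL(T_ah'_aT_a)\sim\sum o(u)h_a(u)$, where $u$ runs over the orderings of $I\setminus\{a\}$. The value $o(u)$ does not depend on the position of $\hat a$ in $u$, so this sum vanishes by Lemma \ref{words}(III). Next,
\[
\cL(h'_aT_aT_a)\sim\sum_{u}o(u)\,h_a(\hat au),
\]
where $u$ now runs over the orderings of $I'$. Lemma \ref{words}(I) gives $h_{a_0}(j_0u)=h_{a_0}(u^*j_0)$, and Lemma \ref{reciprocity}(I) gives $h_{j_0}(a_0u)\sim h_{a_0}(uj_0)$. The two values of $a$ therefore contribute
\[
\sum_u\big(o(u^*)+o(u)\big)h_{a_0}(uj_0)=M_{a_0j_0}.
\]

\smallskip
\textit{The second sum on the right side.} For $a\in I$, put $M_a=\sum_{j\in I\setminus\{a\}}\bar w_jM_{aj}$. The polynomial $[h'_a,T_a]$ is invariant under reversal, and its coefficients are negligible except on the orderings of $I$. Hence
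\[
\cL\big(\big[\ell_a,[h'_a,T_a]\big]\big)\sim\cD(\ell_a)\big(\cD(h'_aT_a)+\cD(T_ah'_a)\big)\sim\cD(\ell_a)M_a,
\]
since $\cD(h'_aT_a)\sim0$ by Lemma \ref{words}(III).

\smallskip
We have shown that
\[
\sum_a\bar v_a\cD(h''_a)\sim M_{a_0j_0}+\sum_{a\in I}\cD(\ell_a)M_a.
\]
Substituting this in Lemma \ref{expansion} and using $M_{aj}\sim M_{ja}$, we get
\[
\epsilon_1\sim M_{a_0j_0}+\sum_{a\in I}\xi_aM_a.
\]
By Lemma \ref{reciprocity}(I),
\[
M_{a_0}+M_{j_0}=M_{a_0j_0}+M_{j_0a_0}\sim0,\qquad
\sum_{a\in I}M_a\sim\sum_{j\in I}\bar w_j\sum_{a\in I\setminus\{j\}}M_{ja}=0.
\]
Since $\xi$ is constant on $\{j_0,a_0\}$ and on $I'$, we conclude that $\sum\xi_aM_a\sim0$.
\end{proof}

\begin{remark}
For even $k$, the words with a doubled letter contribute a second copy of $M_{a_0j_0}$, and $\epsilon_1$ is negligible. This agrees with the hermitian symmetry. The diagonal entries of a hermitian matrix over $\OO$ lie in $\Z_2[\zeta+\zeta^{-1}]$, so their $\varpi$-adic valuation is even.
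\end{remark}

\section{The Main Result}

Let $\mathcal B\subset P$ be the set of generic points for which $\Sel_{2^\infty}(A_d/K)$ is infinite. The next proposition shows that each odd level gives a new chance for the corank to drop.

\begin{proposition}\label{drop}
Let $3\leq k\leq k_0$ be odd, and let $\mathcal C$ be a cell of level $k$ that meets $\mathcal B$. Then
\[
\#\{\bp\in\mathcal C:\ D_{k+2}(\bp)=D_{k-1}(\bp)\}\leq\tfrac12|\mathcal C|+\exp(-e^{L/200})\,|P|.
\]
\end{proposition}

\begin{proof}
Choose $\bp^0\in\mathcal C\cap\mathcal B$. The matrix $\cA'(\bp^0)$ is square, so both its kernel and its left kernel have rank at least $2$, by Lemma \ref{kernel}. Choose primitive vectors $w$ and $v$ in them whose coordinate at $1\in[r]$ is zero. We regard $v$ as an element of $\OO^{[r]\sqcup\cG}$ that annihilates $W$. Then $\bar w\in\mathcal S\setminus\{0,\theta\}$. By Lemma \ref{dual}, $\bar v=\psi^\dagger$ for some $\psi\in\mathcal S\setminus\{0,\theta\}$. We define $\epsilon_0$ and $\epsilon_1$ by \eqref{digits}.

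Suppose that $\bp\in\mathcal C$ satisfies $D_{k+2}(\bp)=D_{k-1}(\bp)$. We claim that $\epsilon_0(\bp)=\epsilon_1(\bp)=0$. In suitable bases, $\cA'(\bp)$ is diagonal with entries $\varpi^{e_i}$, where $e_i\leq k-2$ or $k+2\leq e_i\leq\infty$. Both $v\cA'(\bp)$ and $\cA'(\bp)w$ vanish modulo $\varpi^k$. So, if $e_i\leq k-2$, the $i$-th coordinates of $v$ and $w$ in these bases are divisible by $\varpi^{k-e_i}$. The corresponding term of $v\cA'(\bp)w$ has valuation at least $2k-e_i\geq k+2$. The other terms also have valuation at least $k+2$, which proves the claim.

It is now enough to find an admissible $I$ such that one of the two digits is $\sim M_{a_0j_0}$ on every $I$-slice of $\mathcal C$. Indeed, Proposition \ref{box norm}, summed over the slices, then bounds the number of zeros of this digit as required.

Suppose first that $\psi\neq\bar w$. Then $\psi$, $\bar w$ and $\psi+\bar w$ lie in $\mathcal S\setminus\{0,\theta\}$, so they are balanced. Hence each of the four values of $(\psi_j,\bar w_j)$ occurs for at least a fifth of the indices in each range, and so for more than $k$ of them. Choose $I'$ in the first range with value $(0,0)$, choose $j_0$ in the first range with value $(0,1)$, and choose $a_0$ in the second range with value $(1,0)$. Lemma \ref{expansion} gives $\epsilon_0\sim M_{a_0j_0}$.

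Suppose now that $\psi=\bar w$. Since $\bar w$ is balanced, the first range contains more than $2k$ indices with $\bar w_j=0$. Let $I'$ consist of $k$ of them with the same value of $\xi$. Next, choose one index with $\bar w_j=1$ in each of the three ranges. Two of these have the same value of $\xi$. Call the smaller one $j_0$ and the larger one $a_0$. Proposition \ref{diagonal} gives $\epsilon_1\sim M_{a_0j_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\mathcal B_k$ be the union of the cells of level $k$ that meet $\mathcal B$, and put
\[
\Psi_k=\frac1{|P|}\sum_{\bp\in\mathcal B_k}2^{D_k(\bp)}.
\]
This sequence is non-increasing and bounded below by $|\mathcal B|/|P|$. By Proposition \ref{generic}, $\Psi_1\leq\exp(o(L/\log L))$.

Let $3\leq k\leq k_0$ be odd. The function $D_{k-1}$ is constant on each cell of level $k$, and it is at most $3L$. Proposition \ref{drop} and \eqref{cells} therefore give
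\[
\Psi_{k+3}\leq\Psi_{k+2}\leq\tfrac34\Psi_{k-1}+2^{3L}\exp\big(e^{L/500}-e^{L/200}\big)\leq\tfrac34\Psi_{k-1}+e^{-L}.
\]
Applying this for $k=3,7,11,\dots$, we obtain
\[
\frac{|\mathcal B|}{|P|}\leq\left(\tfrac34\right)^{k_0/4-1}\Psi_1+4e^{-L}\ll\exp(-cL/\log L).
\]
By Proposition \ref{generic}, the same bound holds for the proportion of all classes in the box with infinite Selmer group. We sum over the boxes and apply Lemma \ref{boxes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n=4$ and $A=E_1$. For one of the two embeddings $\Z[i]\to\operatorname{End}_K(E_1)$, we have $A_d=E_d$ for all $d$. So Theorem \ref{general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{average}]
Let $\omega(d)$ count the primes with $\nu_\fp(d)\not\equiv0\pmod n$. The isogeny $\varpi$ of $A_d$ has kernel $\Z/2\Z$, and descent through it gives $\rank A_d(K)\ll\omega(d)+1$. The sum of $(\omega(d)+1)^2$ over $H(d)\leq X$ is $O(XL^2)$. By Cauchy--Schwarz and Theorem \ref{general}, the sum of the ranks is $O\big(L\sqrt{X\mathcal E_c(X)}\big)=o(X)$.
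\end{proof}

\section{Central values of $y^2=x^3-dx$ over $\Q(i)$}

Let $E$ be an elliptic curve over an imaginary quadratic field $K$, with complex multiplication by the ring of integers of $K$. We use two results.
\begin{itemize}
\item[(I)] If $\Sel_{p^\infty}(E/K)$ is finite for some prime $p$, then $L(E/K,1)\neq0$ \cite[Theorem 1.1]{BT}. The prime $p=2$ is allowed.
\item[(II)] If $L(E/K,1)\neq0$, then $E(K)$ and the Tate--Shafarevich group of $E/K$ are finite, and the Birch and Swinnerton-Dyer formula for $L(E/K,1)$ holds \cite{BF}.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{bsd}]
The fourth power free elements of $\Z[i]$ form a set of representatives for $\Q(i)^\times/\Q(i)^{\times4}$, and their height is their norm. By Theorem \ref{main}, the hypothesis of (I) holds with $p=2$ for all but $O(\mathcal E_c(X))$ of those of norm at most $X$. We conclude by (I) and (II).
\end{proof}

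Our argument needs the prime factors of $d$ to be numerous and to vary independently. It therefore gives no information about thin subfamilies, such as prime $d$ or $d\in\Z$. In particular, it gives no new case of Watkins's conjecture over $\Q$.

\end{document}
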